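\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{Op}[thm]{Open Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Smash-nilpotence on hypersurfaces]{Smash-nilpotence of small cycles on hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1995, Voevodsky conjectured that every numerically trivial algebraic cycle is smash-nilpotent. We prove this on every smooth cubic hypersurface of dimension $n$, in any characteristic, for all cycles of dimension at most $n/4$ or of codimension at most $(n+2)/4$. The earlier results for arbitrary smooth cubics cover dimensions and codimensions $O(\sqrt n)$. For hypersurfaces of degree $d\geq 4$, we extend the known range from order $n^{1/(d-1)}$ to order $n^{1/(d-2)}$. The proof is a version of Weyl differencing for algebraic cycles. We give applications to cycles on products and to the geometric coniveau of the square of a cubic.
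\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth projective variety over an algebraically closed field $k$. We write $\CH_j(X)$ for its Chow group of $j$-cycles with rational coefficients. A basic problem is to understand the classes that intersection numbers do not detect. A class $\alpha$ is called \emph{smash-nilpotent} if some exterior power $\alpha\times\dots\times\alpha$ is zero in $\CH_*(X\times\dots\times X)$. Such a class is numerically trivial, and the converse is expected.

\begin{conj}[Voevodsky \cite{Voe}]\label{voe}
Every numerically trivial class in $\CH_j(X)$ is smash-nilpotent.
\end{conj}

This conjecture implies that homological and numerical equivalence agree, and it implies Bloch's conjecture for surfaces with $p_g=0$. Voevodsky \cite{Voe} and Voisin \cite{Voi} proved that algebraically trivial classes are smash-nilpotent, which settles the cases of zero-cycles and divisors. The other known cases include abelian threefolds \cite{KS}, one-cycles on varieties dominated by products of curves \cite{Se}, and certain quadric fibrations and intersections of quadrics \cite{BMT}.

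Now let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d$. Hodge theory and the Bloch--Beilinson conjectures predict that
\begin{equation}\label{pred}
\CH_j(X)=\QQ\qquad\text{whenever } (j+1)d\leq n+1
\end{equation}
(see \cite{Pa,ELV}). Paranjape \cite{Pa} proved that $\CH_j(X)=\QQ$ once $n$ is large enough in terms of $d$ and $j$. Esnault, Levine and Viehweg \cite{ELV} showed that $\binom{j+d}{j+1}\leq n+1$ suffices, and their bound was refined by Otwinowska \cite{Ot} and by Hirschowitz and Iyer \cite{HI}. By decomposing the diagonal, one deduces Conjecture \ref{voe} for cycles of dimension at most $j+1$ or of codimension at most $j+2$.

All these results move cycles along linear spaces contained in $X$. A general hypersurface of fixed degree $d\geq3$ contains linear spaces only up to dimension $O(n^{1/(d-1)})$, so this is as far as they can reach. To our knowledge, Conjecture \ref{voe} was not known on arbitrary smooth hypersurfaces in any range of larger order. For cubics, the known range has size $O(\sqrt n)$, while the range in \eqref{pred} is linear in $n$.

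\subsection{The main results and ideas}
\subsubsection{Statements}
Our first result gives a linear range for cubics.

\begin{thmA}
Let $X\subset\PP^{n+1}$ be a smooth cubic hypersurface over an algebraically closed field. Then every numerically trivial class on $X$ of dimension at most $n/4$, or of codimension at most $(n+2)/4$, is smash-nilpotent.
\end{thmA}

Thus Conjecture \ref{voe} holds for about half of the Chow groups of every smooth cubic. We do not prove the conjecture in the remaining dimensions, and we do not prove the stronger statement \eqref{pred}.

Theorem A is a special case of a result on exterior products of two cycles.

\begin{thmB}
Let $X$ be a smooth complete intersection of dimension $n\geq1$ over an algebraically closed field, and let $\ell\geq0$ be an integer. Assume that one of the following conditions holds:
\begin{itemize}
\item[(a)] $X\subset\PP^{n+r+1}$ is defined by $r\geq0$ quadrics and one cubic, and $\ell\leq n/2-r$;
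\item[(b)] $X\subset\PP^{n+1}$ is a hypersurface of degree $d\geq4$, and $\binom{\ell+d-1}{d-2}\leq n+2$.
\end{itemize}
Let $\alpha$ and $\beta$ be numerically trivial classes on $X$. The following assertions hold:
\begin{itemize}
\item[(i)] If $\dim\alpha+\dim\beta\leq \ell-1$ or $\operatorname{codim}\alpha+\operatorname{codim}\beta\leq\ell$, then $\alpha\times\beta=0$ in $\CH_*(X\times X)$.
\item[(ii)] If $\dim\alpha+\dim\beta\leq\ell$ or $\operatorname{codim}\alpha+\operatorname{codim}\beta\leq\ell+1$, then $\alpha\times\beta$ is algebraically trivial.
\item[(iii)] If $2\dim\alpha\leq\ell$ or $2\operatorname{codim}\alpha\leq\ell+1$, then $\alpha$ is smash-nilpotent.
\end{itemize}
\end{thmB}

In particular, for fixed $d\geq4$, Conjecture \ref{voe} holds for $j$-cycles on all smooth hypersurfaces of degree $d$ and dimension $n\geq\binom{2j+d-1}{d-2}-2$. This bound has order $j^{d-2}$, where the earlier bounds have order $j^{d-1}$.

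\subsubsection{The idea of the proof}
The first step in estimating an exponential sum with a cubic phase $f$ is Weyl's identity
\[
\Big|\sum_x\psi(f(x))\Big|^2=\sum_v\sum_x\psi\big(f(x+v)-f(x)\big),
\]
in which the inner sums have quadratic phases (see, e.g., \cite{Da}). One pays for the lower degree by squaring. Smash-nilpotence is a property for which squaring costs nothing, since $\alpha$ is smash-nilpotent if and only if $\alpha\times\alpha$ is.

For $X=\{f=0\}$, the geometric counterpart of the left hand side is the hypersurface
\[
W=\{[x:y]\mid f(x)=f(y)\}.
\]
Away from the diagonal, the map $[x:y]\mapsto[y-x]$ fibres $W$ in affine varieties of degree at most $d-1$. Hence the small cycles on $W$ are determined by their degrees. On the other hand, $W$ contains the join of any two cycles on $X$, and we recover their exterior product from this join.

The geometry relating $X\times X$ to $W$ goes back to the inductive structure of Fermat varieties found by Shioda and Katsura \cite{SK}. Our fibration lemma is of a standard type (see \cite{Vi}). The last step is the decomposition of the diagonal of Bloch and Srinivas \cite{BS}, in the iterated form of \cite{Pa,La}.

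\subsection{Some applications}
\subsubsection{Cycles on products}
The method also applies to families of cycles with an arbitrary parameter space.

\begin{thmC}
Let $X\subset\PP$ and $\ell$ be as in Theorem B, where $\PP$ is the ambient projective space. Let $B$ be a smooth projective variety and suppose that $2j<\ell$. If $\alpha\in\CH_j(X\times B)$ has image zero in $\CH_j(\PP\times B)$, then $\alpha\times\alpha=0$. Consequently, if Conjecture \ref{voe} holds for cycles of dimension at most $j$ on $B$, then it holds for $j$-cycles on $X\times B$.
\end{thmC}

\subsubsection{Geometric coniveau}
Let $X$ be a smooth complex cubic of dimension $n$. The generalized Hodge conjecture predicts that the tensor square of its primitive cohomology is supported in codimension $2\lfloor (n+1)/3\rfloor$ on $X\times X$. Linear spaces on $X$ give a codimension of order $\sqrt n$. We obtain asymptotically three quarters of the predicted value.

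\begin{thmD}
Let $X$ be a smooth complex cubic hypersurface of dimension $n\geq1$. There is a closed subset of $X\times X$ of codimension at least $\lfloor n/2\rfloor$ on whose complement every class in $H^n_{\rm prim}(X,\QQ)\otimes H^n_{\rm prim}(X,\QQ)$ vanishes.
\end{thmD}

For $n=4$ this is optimal, because the tensor square has a non-zero part of type $(6,2)$.

\section{Preliminaries}

\subsection{Chow groups}\label{chow}
All schemes are of finite type over a field, and subvarieties are closed and integral. All Chow groups have rational coefficients. We refer to \cite{Fu} for intersection theory, and we use the following standard facts.
\begin{itemize}
\item If $Z'\subset Z$ is closed, then $\CH_j(Z')\to\CH_j(Z)\to\CH_j(Z\setminus Z')\to0$ is exact.
\item Push-forward by a proper surjective morphism is surjective.
\item Extension of the ground field is injective on Chow groups.
\item If $Z\to T$ is a morphism to a variety of dimension $t$ with generic point $\eta$, then $\CH_{j-t}(Z_\eta)$ is the direct limit of the groups $\CH_j(Z_U)$ over the dense open subsets $U$ of $T$.
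\end{itemize}

Let $\sigma$ be a section of a vector bundle $\mathcal E$ of rank $e$ on $Z$, and let $i:Z(\sigma)\to Z$ be its zero scheme. There is a refined Gysin map
\[
\sigma^!:\CH_j(Z)\to\CH_{j-e}(Z(\sigma)),
\]
which commutes with proper push-forward and flat pull-back. It satisfies
\begin{equation}\label{gysin}
i_*\sigma^!=c_e(\mathcal E)\cap(\cdot),\qquad \sigma^!i_*=c_e(i^*\mathcal E)\cap(\cdot)
\end{equation}
(see \cite[Sections 6.2, 6.3 and 14.1]{Fu}). No regularity assumption on $Z$ or $\sigma$ is needed.

\begin{defn}
Let $\ell\geq0$ be an integer, and let $Z$ be a scheme over an algebraically closed field. We say that $Z$ is \emph{$\ell$-acyclic} if $\CH_j(Z)=0$ for all $j\leq\ell$. If $Z$ is closed in a projective space, we say that $Z$ is \emph{$\ell$-trivial} if $\deg:\CH_j(Z)\to\QQ$ is injective for all $j\leq\ell$.
\end{defn}

\begin{lem}\label{fib}
Let $Z\to B$ be a morphism of $k$-schemes and let $A$ be a subspace of $\CH_j(Z)$. Suppose that for every subvariety $T\subset B$, with generic point $\eta$, the group $\CH_{j-\dim T}(Z_\eta)$ is spanned by restrictions of classes in $\CH_j(Z_T)$ whose images in $\CH_j(Z)$ belong to $A$. Then $A=\CH_j(Z)$.

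In particular, if all geometric fibres of $Z\to B$ are $\ell$-acyclic, then so is $Z$.
\end{lem}

\begin{proof}
We show by induction on $\dim T$ that the image of $\CH_j(Z_T)$ is contained in $A$. Let $\gamma\in\CH_j(Z_T)$. After subtracting classes as in the hypothesis, we can assume that $\gamma$ restricts to zero on $Z_\eta$. Then it restricts to zero on $Z_U$ for some dense open subset $U$ of $T$. Hence $\gamma$ is a sum of classes lying over the irreducible components of $T\setminus U$, and the induction hypothesis applies. The last assertion is the case $A=0$.
\end{proof}

\subsection{Correspondences and equivalence relations}\label{corr}
Correspondences between smooth projective varieties preserve numerical triviality and algebraic triviality. A numerically trivial zero-cycle is algebraically trivial. With rational coefficients, the same is true for divisors \cite{Ma}. The smash-nilpotent classes of a given dimension form a subspace, and the exterior product of a smash-nilpotent class with any class is smash-nilpotent.

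\begin{prop}[\cite{Voe,Voi}]\label{VV}
Every algebraically trivial class on a smooth projective variety is smash-nilpotent.
\end{prop}

Let $X$ be a smooth complete intersection of dimension $n\geq1$ and degree $\delta$, with hyperplane class $h$. We set
\[
\pi=[\Delta_X]-\frac1\delta\sum_{i=0}^n h^i\times h^{n-i}\in\CH_n(X\times X).
\]
This is a symmetric idempotent correspondence. We have $\pi_*h^i=0$ for all $i$, and $\pi_*\alpha=\alpha$ if $\alpha$ is numerically trivial. Over $\mathbb C$, it acts on cohomology as the projector onto $H^n_{\rm prim}(X,\QQ)$.

We denote by $\Pi=\pi\otimes\pi$ the product correspondence on $X\times X$. It is again symmetric and idempotent. For every class $\beta$ on $X$ we have
\begin{equation}\label{kill}
\Pi_*(h^i\times\beta)=\Pi_*(\beta\times h^i)=0.
\end{equation}
Since $\Pi$ is symmetric, it follows that
\begin{equation}\label{degzero}
\deg\big(\gamma\cdot(h^a\times h^b)\big)=0\qquad\text{if }\gamma\in\Pi_*\CH_{a+b}(X\times X).
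\end{equation}

The next lemma is a form of the argument of \cite{BS,Pa,La}. We include the proof.

\begin{lem}\label{BS}
Let $T$ be a smooth projective variety of dimension $D$ over $k$, let $p\in\CH_D(T\times T)$ be idempotent, and let $0\leq\ell\leq D$. Suppose that $p_*\CH_j(T_K)=0$ for all $j<\ell$ and all algebraically closed fields $K\supset k$. Then there are a smooth projective scheme $S$ of pure dimension $D-\ell$ and classes
\[
\Phi\in\CH_{D-\ell}(T\times S),\qquad \Psi\in\CH_D(S\times T)
\]
such that $p=\Psi\circ\Phi$.
\end{lem}

\begin{proof}
For $\ell=0$ we take $S=T$, $\Phi=[\Delta_T]$ and $\Psi=p$. Suppose that $(S,\Phi,\Psi)$ has been constructed for some $i<\ell$ in place of $\ell$. Since $p$ is idempotent, we can replace $\Psi$ by $p\circ\Psi$.

Let $\eta$ be a generic point of $S$. The restriction of $\Psi$ to $\eta\times T$ belongs to $p_*\CH_i(T_{k(\eta)})$, so it is zero. Therefore $\Psi$ is supported on $S'\times T$ for a closed subset $S'\subset S$ of pure codimension one. By de Jong's theorem \cite[Theorem 4.1]{dJ}, there are a smooth projective scheme $S^+$ of pure dimension $D-i-1$ and a morphism $\nu:S^+\to S$ with image $S'$. Then, for some $\Psi^+\in\CH_D(S^+\times T)$, we have
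\[
\Psi=(\nu\times\mathrm{id})_*\Psi^+=\Psi^+\circ{}^t\Gamma_\nu,
\]
where $\Gamma_\nu$ is the graph of $\nu$ (see \cite[Proposition 16.1.1]{Fu}). The triple $(S^+,{}^t\Gamma_\nu\circ\Phi,\Psi^+)$ has the required properties for $i+1$.
\end{proof}

\section{Small cycles on varieties defined by equations of low degree}

In this section the ground field is algebraically closed, of any characteristic. We make no smoothness or transversality assumptions, since the results will be applied to all fibres of a family.

\subsection{Systems of quadrics}

\begin{lem}\label{onequad}
Let $q$ be a quadratic form on $\PP^m$, possibly zero. If $2\ell\leq m-2$, then $Q=\{q=0\}$ is $\ell$-trivial.
\end{lem}

\begin{proof}
In suitable coordinates we have $q=u_1v_1+\dots+u_av_a+\epsilon w^2$, where $\epsilon\in\{0,1\}$ and $2a\leq m+1$. Let $\Lambda\subset Q$ be the linear space $\{u_1=\dots=u_a=\epsilon w=0\}$. Its complement in $Q$ is the union of the strata
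\[
Q\cap\{u_1=\dots=u_{i-1}=0,\ u_i\neq0\}\simeq\Aff^{m-i},\qquad 1\leq i\leq a.
\]
Each stratum has dimension at least $(m-1)/2>\ell$, so it is $\ell$-acyclic. Thus $\CH_j(\Lambda)\to\CH_j(Q)$ is surjective for $j\leq\ell$. Since $\Lambda$ is $\ell$-trivial, so is $Q$.
\end{proof}

To treat several quadrics, we replace them by the single equation $\sum\lambda_iq_i=0$. This is the Cayley trick; see \cite{Ji} for its effect on Chow groups.

\begin{prop}\label{quads}
Let $Z\subset\PP^m$ be defined by quadratic forms $q_1,\dots,q_s$, where $s\geq1$. If $2\ell\leq m-2s$, then $Z$ is $\ell$-trivial.
\end{prop}

\begin{proof}
Let $\xi$ and $h$ be the two hyperplane classes on $\PP^{s-1}\times\PP^m$. Let $\mathcal Q$ be the zero scheme of the section $\sigma=\sum\lambda_iq_i$ of $\cO(1,2)$. Fix $0\leq j\leq\ell$ and put $e=j+s-1$, so that $2e\leq m-2$.

We first show that
\begin{equation}\label{surj}
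\sigma^!:\CH_{e+1}(\PP^{s-1}\times\PP^m)\to\CH_e(\mathcal Q)
\end{equation}
is surjective. Let $T\subset\PP^{s-1}$ be a subvariety of dimension $t$ with generic point $\eta$. By Lemma \ref{onequad}, the degree is injective on $\CH_{e-t}(\mathcal Q_\eta)$. The class $\sigma^![T\times\PP^{e-t+1}]$ restricts to a class of degree $2$ on $\mathcal Q_\eta$, which therefore spans this group. So Lemma \ref{fib} applies to $\mathcal Q\to\PP^{s-1}$ and gives the surjectivity.

Now let $\gamma\in\CH_j(Z)$ have degree zero. Let $i:\PP^{s-1}\times Z\to\mathcal Q$ be the inclusion and put $\Gamma=[\PP^{s-1}]\times\gamma$. By \eqref{surj}, we have $i_*\Gamma=\sigma^!\theta$ for a class
\[
\theta=\sum_{a=0}^{s-1}c_a\xi^ah^{m-1-j-a}.
\]
Pushing forward to $\PP^{s-1}\times\PP^m$ and using \eqref{gysin}, we get $(\xi+2h)\theta=0$. If $a$ were the least index with $c_a\neq0$, the non-zero monomial $\xi^ah^{m-j-a}$ would have coefficient $2c_a$ in this product. Hence $\theta=0$, and so $i_*\Gamma=0$.

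Let $\mathcal K$ be the kernel of the surjection $\cO^s\to\cO(1,0)$ given by $(\lambda_1,\dots,\lambda_s)$. On $\mathcal Q$, the tuple $(q_1,\dots,q_s)$ is a section $\tau$ of the bundle $\mathcal K\otimes\cO(0,2)$ of rank $s-1$. Its zero scheme is $\PP^{s-1}\times Z$. Since $c(\mathcal K)=(1+\xi)^{-1}$, it follows from \eqref{gysin} that
\[
0=\tau^!i_*\Gamma=\sum_{a=0}^{s-1}(-\xi)^a(2h)^{s-1-a}\cap\Gamma
\]
in $\CH_j(\PP^{s-1}\times Z)$. Only the term $a=s-1$ survives the push-forward to $Z$, and it gives $(-1)^{s-1}\gamma$. Thus $\gamma=0$.
\end{proof}

\subsection{Hypersurfaces of higher degree and affine varieties}
We need the following case of the main theorem of Esnault, Levine and Viehweg. It is used only for case (b) of Theorem B.

\begin{prop}[\cite{ELV}, Theorem 4.6]\label{ELV}
Let $Z\subset\PP^m$ be the zero set of a non-zero form of degree $e\geq3$, possibly singular or reducible. If $\binom{\ell+e}{\ell+1}\leq m$, then $\CH_j(Z)\simeq\QQ$ for $0\leq j\leq\ell$. In particular, $Z$ is $\ell$-trivial.
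\end{prop}

\begin{cor}\label{affine}
A closed subscheme $Z\subset\Aff^N$ is $\ell$-acyclic in each of the following cases:
\begin{itemize}
\item[(i)] $Z$ is defined by $c$ polynomials of degree at most $1$ and $s\geq1$ polynomials of degree at most $2$, and $2\ell\leq N-c-2s$;
\item[(ii)] $Z$ is defined by one polynomial of degree at most $e$, where $e\geq3$ and $\binom{\ell+e}{\ell+1}\leq N$.
\end{itemize}
\end{cor}

\begin{proof}
In case (i), the linear equations define either the empty set or an affine space of dimension at least $N-c$. So we can assume that $c=0$. In case (ii), we have $N\geq\ell+3$, so we can assume that the polynomial is non-zero, and we put $s=1$.

Homogenize the equations to degree $2$ in case (i) and to degree $e$ in case (ii). We obtain $\overline Z\subset\PP^N$ with $Z=\overline Z\setminus H$, where $H$ is the hyperplane at infinity. By Propositions \ref{quads} and \ref{ELV}, $\overline Z$ is $\ell$-trivial. Moreover,
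\[
\dim(\overline Z\cap H)\geq N-1-s\geq\ell .
\]
So for $0\leq j\leq\ell$, the set $\overline Z\cap H$ contains a subvariety of dimension $j$. It has positive degree, so its class spans $\CH_j(\overline Z)$. Hence $\CH_j(Z)=0$.
\end{proof}

\section{Weyl differencing for algebraic cycles}\label{weyl}

Throughout this section, $\PP=\PP^{N-1}$ and
\[
X=\{g_1=\dots=g_r=f=0\}\subset\PP
\]
is a smooth complete intersection of dimension $n=N-r-2\geq1$, where $f$ has degree $d$. We put $Y=\{g_1=\dots=g_r=0\}$, so that $Y=\PP$ if $r=0$. The scheme $Y$ may be singular. It has pure dimension $n+1$, and $X$ is a Cartier divisor on it.

For an algebraically closed field $K\supset k$ and a non-zero vector $v\in K^N$, we set
\[
Z_v=\{x\in\Aff_K^N\mid g_i(x)=g_i(x+v)=0\ \text{ for all } i,\quad f(x+v)=f(x)\}.
\]
The aim of this section is to prove the following proposition.

\begin{prop}\label{key}
Let $0\leq\ell\leq n+1$. Suppose that for every algebraically closed field $K\supset k$, the following conditions hold:
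\begin{itemize}
\item[(H1)] $Y_K$ is $\ell$-trivial;
\item[(H2)] $Z_v$ is $\ell$-acyclic for every non-zero $v\in K^N$.
\end{itemize}
Then $\Pi_*\CH_j(X_K\times X_K)=0$ for all $j<\ell$ and all such fields $K$.
\end{prop}

The hypotheses are preserved when $k$ is replaced by $K$, so it is enough to prove the conclusion over $k$. We assume (H1) and (H2) for the rest of the section.

\subsection{Cycles on the difference variety}
We consider
\[
W=\{[x:y]\in\PP^{2N-1}\mid g_i(x)=g_i(y)=0\ \text{ for all } i,\quad f(x)=f(y)\}.
\]

\begin{lem}\label{W}
The scheme $W$ is $\ell$-trivial.
\end{lem}

\begin{proof}
Let $\Delta\subset\PP^{2N-1}$ be the linear space $\{x=y\}$. The morphism
\[
W\setminus\Delta\to\PP,\qquad [x:y]\mapsto[y-x],
\]
has geometric fibre $Z_v$ over $[v]$, as one sees by scaling so that $y=x+v$. By (H2) and Lemma \ref{fib}, $W\setminus\Delta$ is $\ell$-acyclic. Therefore $\CH_j(W\cap\Delta)\to\CH_j(W)$ is surjective for $j\leq\ell$. The linear isomorphism $\Delta\simeq\PP$ identifies $W\cap\Delta$ with $Y$, so the lemma follows from (H1).
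\end{proof}

\begin{lem}\label{boundary}
Let $j<\ell$. Then $\Pi_*$ kills the images of the Gysin maps
\[
\CH_{j+1}(Y\times X)\to\CH_j(X\times X),\qquad\CH_{j+1}(X\times Y)\to\CH_j(X\times X).
\]
\end{lem}

\begin{proof}
By symmetry, it suffices to treat the first map. We apply Lemma \ref{fib} to the projection $Y\times X\to X$. Let $T\subset X$ be a subvariety with generic point $\eta$, and put $i=j+1-\dim T$. We can assume that $i\geq0$, and we have $i\leq\ell\leq n+1$. By (H1), the group $\CH_i(Y_\eta)$ is spanned by the restriction of $(h^{n+1-i}\cap[Y])\times[T]$.

Hence $\CH_{j+1}(Y\times X)$ is spanned by classes of the form $(h^a\cap[Y])\times\beta$. The Gysin map sends such a class to $h^a\times\beta$, which is killed by $\Pi_*$ by \eqref{kill}.
\end{proof}

\subsection{Recovering a cycle from its join}
Let $\mathcal P\to\PP\times\PP$ be the bundle of lines in $\cO(-1,0)\oplus\cO(0,-1)$, and let $\mathcal L$ be the dual of its tautological line bundle. The two components of the tautological inclusion are sections
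\[
s\in H^0(\mathcal P,\mathcal L\otimes\cO(-1,0)),\qquad t\in H^0(\mathcal P,\mathcal L\otimes\cO(0,-1))
\]
without common zeros. There is a morphism
\[
b:\mathcal P\to\PP^{2N-1},\qquad([x],[y],[s:t])\mapsto[sx:ty],
\]
with $b^*\cO(1)=\mathcal L$. It is an isomorphism over the open set $\Omega=\{x\neq0,\ y\neq0\}$, and $b^{-1}(\Omega)=\{st\neq0\}$.

Let $\widetilde W$ be the closed subscheme of $\mathcal P|_{Y\times Y}$ defined by
\[
s^df(x)=t^df(y).
\]
Then $b$ maps $\widetilde W$ to $W$ and identifies $\widetilde W\cap\{st\neq0\}$ with $W\cap\Omega$. The complement of this open set in $\widetilde W$ is the disjoint union of
\[
D_s=\widetilde W\cap\{s=0\}\simeq Y\times X\qquad\text{and}\qquad D_t=\widetilde W\cap\{t=0\}\simeq X\times Y.
\]
The scheme $\widetilde W$ also contains $E=\mathcal P|_{X\times X}$. We denote by $\iota:E\to\widetilde W$ the inclusion and by $\varphi:E\to X\times X$ the projection, which is a $\PP^1$-bundle.

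\begin{lem}\label{retract}
For every $j$ there is a linear map $\rho:\CH_{j+1}(\widetilde W)\to\CH_j(X\times X)$ with the following properties:
\begin{itemize}
\item[(i)] $\rho(\iota_*\varphi^*\gamma)=-d\gamma$ for all $\gamma\in\CH_j(X\times X)$;
\item[(ii)] the compositions of $\rho$ with the push-forwards from $D_s$ and $D_t$ are the two Gysin maps of Lemma \ref{boundary}.
\end{itemize}
\end{lem}

\begin{proof}
On $\widetilde W$, the expressions $f(x)/t^d$ and $f(y)/s^d$ agree wherever both are defined. They glue to a section $u$ of the line bundle
\[
\mathcal U=\cO(d,d)\otimes\mathcal L^{-d}.
\]
We have $f(x)=t^du$ and $f(y)=s^du$. Since $s$ and $t$ have no common zero, the zero scheme of $u$ is $E$. We set $\rho=\varphi_*\circ u^!$.

The bundle $\mathcal U$ has degree $-d$ on the fibres of $\varphi$. By \eqref{gysin}, we get
\[
\rho(\iota_*\varphi^*\gamma)=\varphi_*\big(c_1(\mathcal U)\cap\varphi^*\gamma\big)=-d\gamma,
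\]
which proves (i).

On $D_s\simeq Y\times X$ the section $t$ has no zeros. It identifies $\mathcal U$ with $\cO(d,0)$ and $u$ with $f(x)$. Moreover, $\varphi$ maps $D_s\cap E$ isomorphically onto $X\times X$. Since $u^!$ commutes with proper push-forward, this proves (ii) for $D_s$. The case of $D_t$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $j<\ell$ and $\gamma\in\Pi_*\CH_j(X\times X)$. We put
\[
\widetilde\gamma=\iota_*\varphi^*\gamma\in\CH_{j+1}(\widetilde W).
\]
By the projection formula and the definition of Segre classes,
\[
\deg(b_*\widetilde\gamma)=\deg\big(c_1(\mathcal L)^{j+1}\cap\varphi^*\gamma\big)=\sum_{a=0}^j\deg\big(\gamma\cdot(h^a\times h^{j-a})\big).
\]
This is zero by \eqref{degzero}. Since $j+1\leq\ell$, Lemma \ref{W} gives $b_*\widetilde\gamma=0$ in $\CH_{j+1}(W)$.

Restricting to $W\cap\Omega$, we see that $\widetilde\gamma$ vanishes on $\widetilde W\setminus(D_s\cup D_t)$. Thus $\widetilde\gamma$ is the sum of a class coming from $D_s$ and a class coming from $D_t$. By Lemma \ref{retract}(ii) and Lemma \ref{boundary}, we have $\Pi_*\rho(\widetilde\gamma)=0$. On the other hand, Lemma \ref{retract}(i) gives
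\[
\Pi_*\rho(\widetilde\gamma)=-d\,\Pi_*\gamma=-d\gamma.
\]
Hence $\gamma=0$.
\end{proof}

\section{Proofs of the main theorems}

\begin{prop}\label{factor}
Let $X$ and $\ell$ be as in Theorem B. There are a smooth projective scheme $S$ of pure dimension $2n-\ell$ and classes
\[
\Phi\in\CH_{2n-\ell}(X^2\times S),\qquad\Psi\in\CH_{2n}(S\times X^2)
\]
such that $\Pi=\Psi\circ\Phi={}^t\Phi\circ{}^t\Psi$.
\end{prop}

\begin{proof}
We check the hypotheses of Proposition \ref{key}. In both cases of Theorem B we have $\ell\leq n$.

In case (a), let $f$ be the cubic and let $g_1,\dots,g_r$ be the quadrics. We have $N=n+r+2$, so that
\[
2\ell\leq n-2r=N-r-2(r+1).
\]
Condition (H1) is clear if $r=0$. If $r\geq1$, it follows from Proposition \ref{quads}, because $2\ell\leq(N-1)-2r$. The scheme $Z_v$ is defined by the $r$ polynomials $g_i(x+v)-g_i(x)$, which have degree at most $1$, and by the $r+1$ polynomials $g_i(x)$ and $f(x+v)-f(x)$, which have degree at most $2$. So (H2) follows from Corollary \ref{affine}(i).

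In case (b), we have $Y=\PP$ and $N=n+2$, so (H1) is clear. The scheme $Z_v$ is defined by one polynomial of degree at most $d-1$, and
\[
\binom{\ell+d-1}{\ell+1}=\binom{\ell+d-1}{d-2}\leq N.
\]
So (H2) follows from Corollary \ref{affine}(ii).

By Proposition \ref{key}, we can apply Lemma \ref{BS} to $T=X^2$ and $p=\Pi$. This gives the first factorization. The second one follows by transposition, since $\Pi$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem B]
Put $\gamma=\alpha\times\beta$. This class is numerically trivial, and $\Pi_*\gamma=\pi_*\alpha\times\pi_*\beta=\gamma$. By Proposition \ref{factor},
\[
\gamma=\Psi_*(\Phi_*\gamma)=({}^t\Phi)_*\big(({}^t\Psi)_*\gamma\big).
\]
Both $\Phi_*\gamma$ and $({}^t\Psi)_*\gamma$ are numerically trivial classes on $S$.

If $\gamma$ has dimension $j$, then $\Phi_*\gamma$ has dimension $j-\ell$. It is zero if $j<\ell$. If $j=\ell$, it is a numerically trivial zero-cycle, so it is algebraically trivial.

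If $\gamma$ has codimension $c$, then $({}^t\Psi)_*\gamma$ has dimension $2n-c$, and hence codimension $c-\ell$ in $S$. It is zero if $c\leq\ell$, because a numerically trivial class of codimension zero vanishes. If $c=\ell+1$, it is a numerically trivial divisor class, so it is algebraically trivial.

This proves (i) and (ii). Under the hypothesis of (iii), the class $\alpha\times\alpha$ is algebraically trivial by (ii). By Proposition \ref{VV}, some exterior power of $\alpha\times\alpha$ vanishes. Thus $\alpha$ is smash-nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem A]
We can assume that $n\geq1$. We apply Theorem B(iii) with $r=0$ and $\ell=\lfloor n/2\rfloor$. For integers $j$ and $c$, the conditions $2j\leq\ell$ and $2c\leq\ell+1$ are equivalent to $4j\leq n$ and $4c\leq n+2$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem C]
For any $\alpha\in\CH_j(X\times B)$, the definition of $\pi$ gives
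\begin{equation}\label{dec}
\alpha=\alpha_0+\frac1\delta\sum_{i=0}^nh^{n-i}\times\beta_i,
\end{equation}
where $\alpha_0=(\pi\otimes\Delta_B)_*\alpha$ and $\beta_i=(\mathrm{pr}_B)_*(h^i\cdot\alpha)\in\CH_{j-i}(B)$.

After reordering the factors, $\alpha_0\times\alpha_0$ is a class in $\CH_{2j}(X^2\times B^2)$ that is fixed by $\Pi\otimes\Delta_{B^2}$. By Proposition \ref{factor}, the action of this correspondence factors through $\CH_{2j-\ell}(S\times B^2)$. This group is zero since $2j<\ell$. Hence $\alpha_0\times\alpha_0=0$.

The classes $\beta_i$ depend only on the image of $\alpha$ in $\CH_j(\PP\times B)$. If this image is zero, then $\alpha=\alpha_0$, which proves the first assertion. If $\alpha$ is numerically trivial, then so is each $\beta_i$. Under the assumption on $B$, every term on the right hand side of \eqref{dec} is then smash-nilpotent, and so is $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem D]
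We use Proposition \ref{factor} with $\ell=\lfloor n/2\rfloor$. Choose a cycle representing ${}^t\Phi$, and let $Z\subset X^2$ be the projection of its support. Then $\dim Z\leq2n-\ell$, and every cohomology class in the image of $({}^t\Phi)_*$ vanishes on $X^2\setminus Z$. Since $\Pi={}^t\Phi\circ{}^t\Psi$ acts as the identity on $H^n_{\rm prim}(X,\QQ)^{\otimes2}$, the theorem follows.
\end{proof}

\section{Some open questions}

\subsection{}
For exponential sums, one takes a square root after differencing. We do not know how to do this for Chow groups.

\begin{Op}
Let $M$ be an effective Chow motive with rational coefficients. Suppose that $\CH_0((M\otimes M)_K)=0$ for all algebraically closed fields $K\supset k$. Does it follow that $\CH_0(M_K)=0$ for all such $K$?
\end{Op}

By Proposition \ref{key} and Lemma \ref{BS}, a positive answer would give $\CH_j(X)=\QQ$ for every smooth cubic $X$ of dimension $n$ whenever $0\leq2j<\lfloor n/2\rfloor$.

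\subsection{}
For exponential sums of degree $d$, one differences $d-1$ times, using the Cauchy--Schwarz inequality at each step. In our setting, a second step would control the fibre square of $W\setminus\Delta$ over $\PP$, whereas smash-nilpotence involves the square over $k$. This is why we lower the degree only once.

\begin{Op}
Let $d\geq4$. Is there a constant $c(d)>0$ such that Conjecture \ref{voe} holds for cycles of dimension at most $c(d)n$ on every smooth hypersurface of degree $d$ and dimension $n$?
\end{Op}

\end{document}
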